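\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{xspace}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\mpc}{$\mathsf{MPC}$\xspace}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\layer}{layer}
\renewcommand{\paragraph}[1]{\par\vspace{0.15cm}\noindent{\bf #1}:}

\begin{document}

\title{$(1+\eps)$-Approximate Densest Subgraph in $\poly(\log\log n)$ Rounds\\ of Low-Memory \mpc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the \emph{low-memory Massively Parallel Computation (\mpc)} model, a graph with $n$ vertices and $m$ edges is spread over machines that hold $n^{\delta}$ words each, for an arbitrarily small constant $\delta>0$. The fastest known $(1+\eps)$-approximation of the \emph{densest subgraph} in this model, due to Ghaffari, Lattanzi, and Mitrovi\'c [ICML'19], takes $\tO(\sqrt{\log n})$ rounds. Later algorithms are faster only at the price of a worse approximation. They simulate the peeling of low-degree vertices, which loses a factor of $2$ even when it is carried out exactly.

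We compute a $(1+\eps)$-approximate densest subgraph in $O(\eps^{-5}\log^5\log n)$ rounds with $\tO(m+n)$ total memory. For constant $\eps$, this is an almost exponential improvement in the number of rounds, and it also lowers the total memory from $\tO(m+n^{1+\delta})$. Our starting point is the degree reduction of Brandt, Fischer, and Uitto, in which the shrinking of a graph pays for the growth of its neighborhoods. We make this idea work at $O(\log\log n)$ degree scales at once, by inspecting larger scales less often.

The same bounds hold for $(1+\eps)$-approximations of the \emph{directed densest subgraph}, of the densest subgraph of a \emph{vertex-weighted hypergraph} of constant rank, and of the \emph{fractional orientation} with minimum out-degree.
\end{abstract}

\section{Introduction}

Finding the dense parts of a network is a basic step in community detection and data mining, and the networks in question often exceed the memory of any single computer. The standard formulation is the \emph{densest subgraph} problem: given a graph $G=(V,E)$, find a nonempty set $U\subseteq V$ that maximizes the density $|E(U)|/|U|$, where $E(U)$ is the set of edges inside $U$. We write $\rho^*$ for the maximum and call a set of density at least $\rho^*/\alpha$ an \emph{$\alpha$-approximation}.

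The problem has been studied since the early days of the \emph{Massively Parallel Computation (\mpc)} model \cite{KSV10,GSZ11}. Bahmani, Kumar, and Vassilvitskii \cite{BKV12} obtained a $(2+\eps)$-approximation, and Bahmani, Goel, and Munagala \cite{BGM14} a $(1+\eps)$-approximation, both in $O(\log n)$ rounds.\footnote{When discussing earlier work, we take $\eps$ to be a constant.} If a machine can store $\tO(n)$ words, then $O(1)$ rounds suffice, because a random sample of $\tO(n)$ edges preserves the answer \cite{MTVV15,EHW16}. With strongly sublinear memory, the best known $(1+\eps)$-approximation is that of Ghaffari, Lattanzi, and Mitrovi\'c \cite{GLM19}, which takes $\tO(\sqrt{\log n})$ rounds. This leaves the following question.

\begin{center}
\begin{minipage}{0.88\linewidth}
\emph{Can a $(1+\eps)$-approximate densest subgraph be found in $o(\sqrt{\log n})$ rounds, or even in $\poly(\log\log n)$ rounds, when every machine has strongly sublinear memory?}
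\end{minipage}
\end{center}

Recent progress has traded accuracy for speed. Ghaffari and Grunau \cite{GG25} approximate the dual problem, orienting the edges with minimum out-degree, within a factor of $O(\log\log n)$ in $\poly(\log\log n)$ rounds. Mitrovi\'c, Pan, and Sheu \cite{MPS26} find a $(4+\eps)$-approximate densest subgraph in $\tO(\log^{1/3}n)$ rounds and a $(6+\eps)$-approximate one in $\tO(\log^{1/4}n)$ rounds. They list even a constant factor in $\poly(\log\log n)$ rounds as an open problem. Both papers simulate the repeated removal of low-degree vertices. That process guarantees no ratio below $2$, so a more accurate simulation of it would not answer the question.

\paragraph{The Low-Memory \mpc Model}
Each machine stores $O(n^{\delta})$ words of $O(\log n)$ bits, where $0<\delta<1$ is any constant. Together, the machines store $\tO(m+n)=(m+n)\poly(\log n)$ words. The input is initially split among them in an arbitrary way. In one round, every machine computes on its own data and then sends and receives $O(n^\delta)$ words. All results below respect both memory bounds, use polynomial local computation, and hold for $1/\poly(\log n)\le\eps\le1$.

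\medskip
We answer the question affirmatively.

\begin{theorem}\label{thm:main}
A $(1+\eps)$-approximate densest subgraph of any graph can be computed w.h.p.\footnote{That is, with probability at least $1-n^{-c}$, where the constant $c$ can be chosen freely.} in $O(\eps^{-5}\log^5\log n)$ rounds of low-memory \mpc.
\end{theorem}

This keeps the approximation ratio of \cite{GLM19} and is almost exponentially faster. It improves on the densest subgraph algorithms of \cite{MPS26} in both ratio and rounds. Moreover, the algorithms of these two papers need $\tO(m+n^{1+\delta})$ total memory, whereas ours needs $\tO(m+n)$.

Theorem~\ref{thm:main} is a special case of a result on hypergraphs. A hypergraph has \emph{rank} $r$ if each edge is a nonempty set of at most $r$ vertices. We allow parallel edges, assume $1\le m\le\poly(n)$, and treat $r$ as a constant. Given vertex weights $\omega$, the density of $U$ is $|E(U)|/\omega(U)$, and $\rho^*$ again denotes its maximum.

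\begin{theorem}\label{thm:hyper}
In a hypergraph of constant rank with vertex weights between $1/\poly(n)$ and $\poly(n)$, a $(1+\eps)$-approximate densest subgraph can be computed w.h.p.\ in $O(\eps^{-5}\log^5\log n)$ rounds of low-memory \mpc.
\end{theorem}

The weights let us handle the \emph{directed densest subgraph} problem of Kannan and Vinay \cite{KV99}. It asks for nonempty vertex sets $U,U'$ of a directed graph that maximize $|E(U,U')|/\sqrt{|U||U'|}$, where $E(U,U')$ is the set of arcs from $U$ to $U'$.

\begin{corollary}\label{cor:directed}
A $(1+\eps)$-approximate directed densest subgraph can be computed w.h.p.\ in $O(\eps^{-5}\log^5\log n)$ rounds of low-memory \mpc.
\end{corollary}

Previously, low-memory algorithms achieved ratio $1+\eps$ in a logarithmic number of rounds \cite{BGM14} and ratio $2+\eps$ in $\tO(\sqrt{\log n})$ rounds \cite{MPQR25}. The constant-round algorithm of Mitrovi\'c and Pan \cite{MP26} needs $\tO(n)$ memory per machine.

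Our algorithm also solves the dual problem. An \emph{assignment} consists of numbers $y_{e,v}\geq0$, one for each edge $e$ and vertex $v\in e$. The \emph{coverage} of $e$ is $\sum_{v\in e}y_{e,v}$, and the \emph{load} of $v$ is $\sum_{e\ni v}y_{e,v}$. A \emph{fractional orientation} is an assignment in which every coverage is $1$. With unit vertex weights, its maximum load is at least $\rho^*$, as the edges inside a set $U$ are assigned entirely to $U$.

\begin{theorem}\label{thm:orient}
In an unweighted hypergraph of constant rank, a fractional orientation with maximum load at most $(1+\eps)\rho^*$ can be computed w.h.p.\ in $O(\eps^{-5}\log^5\log n)$ rounds of low-memory \mpc.
\end{theorem}

\subsection*{Related Techniques}

We build on the work of Brandt, Fischer, and Uitto \cite{BFU18} on matching and maximal independent set in sparse graphs; Behnezhad et al.\ \cite{BDHK18} obtained the same results independently. From \cite{BFU18} we take the reduction of degrees by a polynomial factor per phase. We also take their way of speeding up a peeling process \cite{BE10}, namely graph exponentiation \cite{LW10} in the memory that earlier peeling steps have freed. Andoni et al.\ \cite{ASS18} reuse memory in a similar way for connectivity.

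Several other ingredients are known. Our balancing procedure is a monotone version of the proportional allocation of Agrawal, Zadimoghaddam, and Mirrokni \cite{AZM18}, which was studied for sparse graphs in \mpc in \cite{LMRS25}. Reading off a dense set from two consecutive level sets of similar size is a standard argument; see \cite{SW20,CQ22,MPQR25}. Our random reduction to small densities is a variant of edge sampling \cite{MTVV15,EHW16}, combined with Charikar's threshold rounding \cite{Cha00}. The passage from directed graphs to vertex weights follows \cite{Cha00,SW20}.

What is new is the treatment of high degrees. The algorithms of \cite{GG25,MPS26} prune large neighborhoods and charge the pruned edges to the approximation ratio. We split the edges at a vertex into buckets that are inspected at different rates, and show that each edge has to be set aside in only an $O(\eps)$ fraction of the phases.

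\section{Algorithm Outline and Roadmap}\label{sec:outline}

In \cite{BFU18}, one peeling step in a graph of maximum degree $\Delta$ enlarges the neighborhood that a vertex must know by a factor of $\Delta$, and shrinks the graph by a factor of $\Delta^{\Omega(1)}$. Because these rates match, many steps can be simulated at once in linear total memory. The fast shrinking, however, comes from a peeling threshold far above the density. With a threshold within $1+\eps$ of the density, the graph shrinks slowly, and its degrees may still be polynomial in $n$.

We restore the match between the two rates by looking at high degrees rarely. Our process shrinks the edge set by a factor $B=\poly(\log n)$ per step, unless it finds a dense set. A group of $B^{O(p)}$ edges at a vertex is inspected only once every $p$ steps, during which the edge set shrinks by $B^p$. When an inspection finds that a group has become polynomially smaller, it would be natural to inspect it more often from then on. But then the dependencies between edges would not be known in advance, and exponentiation would fail. We therefore drop the edges of that group for the rest of the current phase, and place them in a smaller group when the next phase starts from scratch. This happens to each edge only $O(\log\log n)$ times, so an average over slightly more phases hardly notices it.

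The outcome is the following test for small densities. Throughout, $\eta\le1/26$ is an accuracy parameter such that $1/\eta$ is an integer bounded by $\poly(\log n)$, and logarithms are to base $2$ unless indicated otherwise. We use the fact that sorting and prefix sums on $\poly(n)$ items take $O(1)$ rounds, deterministically and with linear total memory \cite{Goo99,GSZ11}.

\begin{lemma}\label{lem:test}
Let $H$ be an unweighted hypergraph of rank $r$ with $4\le m\le\poly(n)$ edges, and let $1\le k\le\poly(\log n)$. A deterministic low-memory \mpc algorithm returns, in $O(\eta^{-5}\log^5\log n)$ rounds, either
\begin{enumerate}[(a)]
\item a nonempty vertex set $X$ with $|E_H(X)|\geq(1-4\eta)k|X|$, or
\item a fractional orientation of $H$ with maximum load at most $(1+6\eta)k$.
\end{enumerate}
\end{lemma}

We first derive our results from this lemma. Let $G$ be the input hypergraph, with weights $\omega$, and let $g$ be a guess for $\rho^*$ between $1/\poly(n)$ and $\poly(n)$. Put $k=\lceil\alpha\eta^{-2}\ln n\rceil$, for a large constant $\alpha$, and $h=rk/\eta$. The random hypergraph $H_g$ has $n_v=\lceil rg\omega(v)/\eta\rceil$ \emph{copies} of each vertex $v$, so that
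\begin{equation}\label{eq:copies}
hg\,\omega(v)\;\le\;kn_v\;\le\;h\big(g\,\omega(v)+\eta/r\big).
\end{equation}
It has $h$ copies of each edge $e$, and each of them consists of one uniformly random copy of every $v\in e$. All these choices are independent. We store only the $hm$ edges of $H_g$, and not its isolated vertices.

\begin{lemma}\label{lem:sample}
The hypergraph $H_g$ has the following properties.
\begin{enumerate}[(i)]
\item If $g\le(1-7\eta)\rho^*$, then $H_g$ has no fractional orientation with maximum load at most $(1+6\eta)k$.
\item W.h.p., every nonempty set $X$ with $|E_{H_g}(X)|\geq(1-4\eta)k|X|$ can be turned, in $O(1)$ rounds, into a set of density larger than $(1-5\eta)g$ in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $U$ be a densest set in $G$, and let $X$ consist of all copies of its vertices. By optimality, every vertex of $U$ lies in an edge of $E(U)$, so $|U|\le r|E(U)|$. By \eqref{eq:copies},
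\[
k|X|\le h\big(g\,\omega(U)+\eta|U|/r\big)\le h|E(U)|\,(g/\rho^*+\eta)\le(1-6\eta)|E_{H_g}(X)|.
\]
Thus $X$ contains more than $(1+6\eta)k|X|$ edges, which rules out such an orientation.

For (ii), fix a nonempty set $X$ of copies, and let $p_v$ be the fraction of the copies of $v$ that lie in $X$. The number $|E_{H_g}(X)|$ is a sum of independent indicators with mean $\mu_X=h\sum_{e\in E}\prod_{v\in e}p_v$. If $\mu_X\le(1-5\eta)k|X|$, then a Chernoff bound gives
\[
\Pr\big[|E_{H_g}(X)|\geq(1-4\eta)k|X|\big]\le e^{-\eta^2k|X|/3}\le n^{-\alpha|X|/3}.
\]
There are at most $n^{\beta}$ vertex copies, for a constant $\beta$ that does not depend on $\alpha$, and hence at most $n^{\beta i}$ sets of size $i$. By a union bound, w.h.p.\ every set $X$ as in (ii) has $\mu_X>(1-5\eta)k|X|$. For such a set, let $U_\tau=\{v:p_v\geq\tau\}$. Using $|X|=\sum_vp_vn_v$ and \eqref{eq:copies}, we get
\[
\int_0^1|E(U_\tau)|\,d\tau=\sum_{e\in E}\min_{v\in e}p_v\geq\frac{\mu_X}{h}>(1-5\eta)g\sum_vp_v\,\omega(v)=(1-5\eta)g\int_0^1\omega(U_\tau)\,d\tau.
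\]
So some $U_\tau$ is nonempty and has density larger than $(1-5\eta)g$. To find a set at least this dense, sort the vertices by decreasing $p_v$, charge each edge to its last vertex, and select the densest prefix by means of prefix sums.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:hyper}]
Let $\eta=1/\lceil26/\eps\rceil$. The value $\rho^*$ lies in a known range between $1/\poly(n)$ and $\poly(n)$. As guesses, we use the $O(\eta^{-1}\log n)$ powers of $1+\eta$ in this range, widened by a factor of $2$ at both ends. We apply Lemma~\ref{lem:test} to all $H_g$ in parallel, convert the returned sets by Lemma~\ref{lem:sample}~(ii), and output the densest result. The hypergraphs $H_g$ have $\tO(m)$ edges in total.

Some guess satisfies $(1-8\eta)\rho^*\le g\le(1-7\eta)\rho^*$. For this guess, the test returns a set, by Lemma~\ref{lem:sample}~(i). The output therefore w.h.p.\ has density at least $(1-5\eta)(1-8\eta)\rho^*\geq(1-\eps/2)\rho^*\geq\rho^*/(1+\eps)$.
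\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orient}]
Run the same tests with $\omega\equiv1$. Some guess satisfies $\rho^*\le(1-5\eta)g\le(1+\eta)\rho^*$. By Lemma~\ref{lem:sample}~(ii), w.h.p.\ the test cannot return a set for this guess, so it returns a fractional orientation of $H_g$. Merge the copies of each vertex, and give each edge of $G$ the average assignment of its $h$ copies. By \eqref{eq:copies}, the load of $v$ is at most $(1+6\eta)kn_v/h\le(1+6\eta)(g+\eta/r)$. This is $(1+O(\eta))\rho^*$, since $\rho^*\geq1/r$. We take $\eta=\Theta(\eps)$ small enough and output the best orientation over all guesses.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:directed}]
Form a bipartite graph with a left and a right copy of each vertex, in which an arc $(u,v)$ joins the left copy of $u$ to the right copy of $v$. For $z>0$, give weight $1/(2z)$ to left copies and weight $z/2$ to right copies. A pair $(U,U')$ then has weight $(|U|/z+z|U'|)/2\geq\sqrt{|U||U'|}$, so its directed density is at least its weighted density. If $z$ is within a factor $1+\eps/3$ of $\sqrt{|U|/|U'|}$, the two densities differ by at most this factor. We apply Theorem~\ref{thm:hyper} with accuracy $\eps/3$, in parallel, for all powers $z$ of $1+\eps/3$ between $1/n$ and $n$. The best pair found is within a factor $(1+\eps/3)^2\le1+\eps$ of the optimum.
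\end{proof}

The rest of the paper proves Lemma~\ref{lem:test}. From now on, $E$ and $m$ refer to the hypergraph $H$ of that lemma. We set
\[
C=\lceil\log\log m\rceil,\qquad N=rC/\eta,\qquad B=\lceil2rk\eta^{-1}\log m\rceil,\qquad d_c=B^{2^c}\quad(0\le c\le C).
\]
Observe that $N\le B\le\poly(\log n)$, that $d_{c+1}=d_c^2$, and that $d_C\geq m$.

\begin{definition}[Classes and Buckets]
An \emph{incidence} is a pair $(e,v)$ with $v\in e\in E$. A \emph{labeling} gives each incidence a \emph{class} in $\{0,\dots,C\}$. The \emph{class-$c$ bucket} of $v$ is the set of edges $e$ for which $(e,v)$ has class $c$. The labeling is \emph{valid} if, for every $c$, each class-$c$ bucket contains at most $d_c^5$ edges.
\end{definition}

An edge lies in at most $r$ buckets, which may have different classes. The algorithm runs in $N$ \emph{phases}, and the labeling changes only between them. Unless a phase finds a dense set, it treats every edge in one of two ways: the edge is almost fully assigned, or it earns a move to a polynomially smaller bucket.

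\begin{lemma}\label{lem:phase}
Given a valid labeling, a deterministic low-memory \mpc algorithm returns, in $O(\eta^{-4}\log^4\log n)$ rounds, either a set $X$ as in Lemma~\ref{lem:test}~(a), or an assignment and a set of \emph{marked} incidences, all of positive class, such that
\begin{enumerate}[(i)]
\item for every vertex $v$ and class $c\geq1$, at most $d_c^2$ incidences of class $c$ at $v$ are marked,
\item every vertex has load at most $(1+\eta)k$, and
\item every edge without a marked incidence has coverage at least $1-3\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Start with all incidences in class $C$. Apply Lemma~\ref{lem:phase} $N$ times, each time to the whole hypergraph $H$. If a phase returns a set, output it and stop. Otherwise, lower the class of every marked incidence by one before the next phase begins.

The labeling stays valid. A class-$C$ bucket has at most $m\le d_C$ edges. A bucket of class $c<C$ starts empty and, by (i), gains at most $d_{c+1}^2=d_c^4$ edges per phase. It therefore never has more than $Nd_c^4\le d_c^5$ edges.

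Suppose that no phase returns a set, and take the average of the $N$ assignments. Its loads are at most $(1+\eta)k$. Each incidence is marked at most $C$ times, so each edge has a marked incidence in at most $rC=\eta N$ phases. Its average coverage is thus at least $(1-\eta)(1-3\eta)\geq1-4\eta$. Rescaling every edge to coverage $1$ gives a fractional orientation with loads at most $(1+\eta)k/(1-4\eta)\le(1+6\eta)k$. The number of rounds is as claimed, because $N=O(\eta^{-1}\log\log n)$.
\end{proof}

We prove Lemma~\ref{lem:phase} in two parts. Section~\ref{sec:central} describes a phase as a centralized algorithm and establishes its guarantees. Section~\ref{sec:mpc} simulates this algorithm exactly in the low-memory \mpc model.

\section{A Centralized Algorithm for One Phase}\label{sec:central}

Fix a valid labeling. Section~\ref{sec:description} defines the algorithm, and Section~\ref{sec:correct} analyzes its two possible outcomes.

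\subsection{Algorithm Description}\label{sec:description}

We use the parameters
\[
q=1+\eta,\qquad b=\lceil\log_qB\rceil,\qquad L=12b^2,\qquad T=\lfloor\log_Bm\rfloor+1.
\]
They satisfy $b=O(\eta^{-1}\log\log n)$ and
\begin{equation}\label{eq:params}
q^b\geq B,\qquad 2r/B\le\eta/k\le\eta,\qquad T/B\le\eta,\qquad B^{T-1}\le m<B^T.
\end{equation}
A phase consists of \emph{steps} $t=0,\dots,T-1$, which remove edges. We denote by $A_t$ the set of edges that remain at the start of step $t$, so $A_0=E$. A step has three parts: an \emph{inspection} of some of the positive classes, a \emph{balancing} procedure on class $0$, and the \emph{peeling} of the low layers that the balancing produces.

\paragraph{Inspection}
For $c=C,C-1,\dots,1$, in this order, class $c$ is inspected if $2^c$ divides $t$. In an inspection, all class-$c$ buckets count their remaining edges simultaneously. If the bucket of $v$ has at most $d_c^2$ of them, then for each such edge $e$, the incidence $(e,v)$ is marked and $e$ is removed. Let $A_t'$ be the set of edges that remain after the inspections of step $t$.

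\paragraph{Balancing}
For an edge $e$, let $e^0$ be the set of vertices $v\in e$ for which $(e,v)$ has class $0$. Every vertex has a \emph{level} $\ell(v)$, which is reset to $0$ in each step. The levels define an assignment of the edges $e\in A_t'$, with \emph{shares}
\[
x_{e,v}=\frac{q^{-\ell(v)}}{\sum_{u\in e^0}q^{-\ell(u)}}\qquad\text{for }v\in e^0.
\]
All other shares are $0$. We perform $L$ \emph{iterations}. In each of them, all vertices whose current load exceeds $k$ simultaneously raise their level by one.

\paragraph{Peeling}
Using the final levels, let $\layer(v)=\lfloor\ell(v)/(6b)\rfloor\in\{0,\dots,2b\}$. For $e\in A_t'$, let $\layer(e)=\min_{v\in e^0}\layer(v)$, or $\layer(e)=2b$ if $e^0$ is empty. We remove the edges in layers below $b$, which leaves
\[
A_{t+1}=\{e\in A_t':\layer(e)\geq b\}.
\]
If $|A_{t+1}|>m/B^{t+1}$, we say that the phase \emph{stalls} in step $t$, and we stop it.

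\subsection{Proof of Correctness}\label{sec:correct}

We show that a phase that stalls exposes a dense set, and that a phase that does not stall yields the assignment. Both arguments use the following properties of the balancing procedure.

\begin{lemma}\label{lem:balance}
In every step, the final shares satisfy the following.
\begin{enumerate}[(i)]
\item A vertex $v$ with $\layer(v)\geq1$ has load at least $k/q$.
\item A vertex $v$ with $\layer(v)<2b$ has load at most $qk$.
\item If $v\in e^0$ and $\layer(v)\geq\layer(e)+2$, then $x_{e,v}\le B^{-6}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An iteration multiplies the denominator of each share by a factor in $[1/q,1]$. It therefore multiplies the load of $v$ by a factor in $[1/q,1]$ if $v$ raises its level, and by a factor in $[1,q]$ otherwise.

A vertex as in (i) has raised its level at least once. Right after the last raise, its load is more than $k/q$, and later iterations do not decrease it. A vertex as in (ii) has level below $L$, so it has kept its level in some iteration. Right after the last such iteration, its load is at most $qk$, and later iterations do not increase it. In (iii), some $u\in e^0$ has $\ell(u)\le\ell(v)-6b$, and so $x_{e,v}\le q^{-6b}\le B^{-6}$.
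\end{proof}

\begin{lemma}\label{lem:stall}
Suppose that the phase stalls in step $t$, and let $F_j=\{e\in A_t':\layer(e)\geq j\}$. Then $|F_j|>|F_{j-1}|/q$ for some $j\in\{1,\dots,b\}$. For any such $j$, the set $X=\bigcup_{e\in F_j}e$ is nonempty and satisfies $|E_H(X)|\geq(1-4\eta)k|X|$.
\end{lemma}

\begin{proof}
As the phase did not stall earlier, we have
\begin{equation}\label{eq:sizes}
|A_s|\le m/B^s<B^{t+1-s}|A_{t+1}|\qquad\text{for all }s\le t.
\end{equation}
In particular, $|F_b|=|A_{t+1}|>|A_t|/B\geq|F_0|/q^b$, so $j$ exists. The set $F_j$ contains $A_{t+1}$ and is therefore nonempty. Every vertex of $X$ has a bucket that meets $F_j$. We count these buckets, treating class $0$ and the positive classes separately.

If the class-$0$ bucket of $v$ meets $F_j$, then $v$ belongs to $V_j=\{u:\layer(u)\geq j\}$. By Lemma~\ref{lem:balance}~(i), each vertex of $V_j$ has load at least $k/q$. Its class-$0$ bucket has at most $B^5$ edges, so by Lemma~\ref{lem:balance}~(iii), the edges outside $F_{j-1}$ contribute at most $B^5\cdot B^{-6}\le\eta k$ to this load. Each edge distributes at most one unit. Hence $|F_{j-1}|\geq(1-2\eta)k|V_j|$, and by the choice of $j$,
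\[
|V_j|\le\frac{|F_j|}{(1-3\eta)k}.
\]

Now let $c\geq1$, and let $s\le t$ be the last step in which class $c$ was inspected. This step exists, as all classes are inspected in step $0$, and it satisfies $t+1-s\le2^c$. By \eqref{eq:sizes}, we get $|A_s|\le d_c|F_j|$. A class-$c$ bucket that meets $F_j$ was not emptied by this inspection, so it contains more than $d_c^2$ edges of $A_s$. Since each edge lies in at most $r$ buckets, there are at most $r|A_s|/d_c^2\le r|F_j|/d_c$ such buckets. Summing over $c\geq1$ gives at most $2r|F_j|/B\le\eta|F_j|/k$ buckets, by \eqref{eq:params}.

Altogether,
\[
|X|\le\frac{|F_j|}{(1-3\eta)k}+\frac{\eta|F_j|}{k}\le\frac{(1+\eta)|F_j|}{(1-3\eta)k}\le\frac{|F_j|}{(1-4\eta)k}.
\]
The claim follows, because $F_j\subseteq E_H(X)$.
\end{proof}

In the other case, we have to combine the shares from up to $T$ steps without adding up their loads. To this end, each vertex takes its own convex combination of the steps. The coefficients change slowly from layer to layer, so the vertices that carry an edge nearly agree on them.

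\begin{lemma}\label{lem:blend}
If the phase does not stall, then its marks and a suitable assignment $y$ satisfy properties (i)--(iii) of Lemma~\ref{lem:phase}. The values $y_{e,v}$ of an edge $e$ are determined by its marks and by the final levels of the vertices of $e^0$ in the steps $t$ with $e\in A_t'$.
\end{lemma}

\begin{proof}
A class-$c$ bucket marks at most $d_c^2$ incidences at a time, and it has no remaining edges afterwards. This proves (i).

Let $D$ be the set of edges that have no marked incidence at the end of the phase, and let $D_t=D\cap A_t$. Note that $D_t\subseteq A_t'$. Since $|A_T|\le m/B^T<1$, every edge $e\in D$ is removed by peeling. In particular, $e^0\neq\emptyset$.

Write $x^t$ and $\layer_t$ for the final shares and the layers of step $t$. Define $f(j)=\min\{1,q^{b-j}\}$ and
\[
a_t(v)=\begin{cases}f(\layer_t(v))&\text{if }\layer_t(v)<2b,\\0&\text{if }\layer_t(v)=2b.\end{cases}
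\]
Let $y^T=0$. For $t=T-1,\dots,0$, let
\[
y^t_{e,v}=a_t(v)\,x^t_{e,v}+\big(1-a_t(v)\big)\,y^{t+1}_{e,v}\qquad\text{for }e\in D_t\text{ and }v\in e^0,
\]
with all other entries equal to $0$. We take $y=y^0$, which depends only on the stated information.

If $a_t(v)>0$, then the load of $v$ under $x^t$ is at most $qk$, by Lemma~\ref{lem:balance}~(ii). By downward induction on $t$, the load of every vertex under $y^t$ is at most $qk$. This proves (ii).

For (iii), we show by downward induction that every $e\in D_t$ has coverage at least $1-2\eta-(T-t)/B$ under $y^t$. There is nothing to show for $t=T$. Let $t<T$ and $\varphi=f(\layer_t(e))$. By Lemma~\ref{lem:balance}~(iii), the vertices of $e^0$ in layers $\layer_t(e)$ and $\layer_t(e)+1$ have a total share of at least $1-rB^{-6}\geq1-\eta$. On these layers, $f$ is at least $\varphi/q$. Moreover, $a_t(v)\geq f(\layer_t(v))-1/B$ for every $v$, because $f(2b)\le1/B$. Therefore
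\begin{equation}\label{eq:fresh}
\sum_{v\in e^0}a_t(v)\,x^t_{e,v}\geq(1-\eta)\frac{\varphi}{q}-\frac1B\geq(1-2\eta)\varphi-\frac1B.
\end{equation}
If $e$ is peeled in step $t$, then $\varphi=1$, and \eqref{eq:fresh} gives the bound. Otherwise, $e\in D_{t+1}$. As $a_t(v)\le\varphi$ for all $v\in e^0$, the coverage of $e$ under $y^t$ is then at least
\[
(1-2\eta)\varphi-\frac1B+(1-\varphi)\left(1-2\eta-\frac{T-t-1}{B}\right)\geq1-2\eta-\frac{T-t}{B}.
\]
This completes the induction. For $t=0$, the bound is at least $1-3\eta$, by \eqref{eq:params}.
\end{proof}

\section{Implementation of a Phase in \mpc}\label{sec:mpc}

A phase can have $\Theta(\log n/\log\log n)$ steps, so we cannot run them one at a time. Instead, we group them into chunks of growing length and simulate each chunk by graph exponentiation, following \cite{BFU18}. Section~\ref{sec:dependencies} bounds the number of edges that can influence a given edge during a chunk. Section~\ref{sec:simulation} collects these edges and accounts for rounds and memory.

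\subsection{Dependencies Within a Chunk}\label{sec:dependencies}

The \emph{state} of an edge $e$ records its vertices, the classes and marks of its incidences, and whether and when it was removed. For each step in which $e$ takes part in the balancing, the state also records the current or final levels of the vertices in $e^0$. A state occupies $\poly(\log n)$ words. Shares and loads are rational numbers with $\poly(\log n)$ bits, so we compute with them exactly.

An \emph{operation of class $c\geq1$} is an inspection of class $c$. An \emph{operation of class $0$} is one balancing iteration, where the last iteration of a step includes the peeling. A step thus has at most $L+C$ operations. We leave the test for stalling aside for the moment.

The state of $e$ after an operation $o$ of class $c$ is determined by the previous states of $e$ and of the edges that share a class-$c$ bucket with $e$. Let $\Gamma_o(e)$ be the set of all these edges, including $e$. As the labeling is valid and $r\le B\le d_c$, we have
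\begin{equation}\label{eq:fanin}
|\Gamma_o(e)|\le r\,d_c^5\le d_c^6.
\end{equation}
For a sequence $I$ of operations that consists of $I_1$ followed by $I_2$, define
\begin{equation}\label{eq:compose}
\Gamma_I(e)=\bigcup_{e'\in\Gamma_{I_2}(e)}\Gamma_{I_1}(e').
\end{equation}
This set does not depend on where $I$ is split. The state of $e$ after $I$ is determined by the states of the edges in $\Gamma_I(e)$ before $I$. Crucially, $\Gamma_I(e)$ depends only on the labeling and on the fixed schedule of operations, so it can be computed before $I$ is executed. Removed edges have no influence. When we work from step $t$ onwards, we may thus restrict all these sets to $A_t$.

Fix a constant $0<\gamma\le1$ with $m^\gamma\le n^{\delta/2}$, and let $R$ be the smallest power of two with $R\geq6(L+C)/\gamma$. Then $R=O(\eta^{-2}\log^2\log n)$. The steps $t<R$ will be run one by one. For $i=0,1,\dots$, we divide the steps $2^iR\le t<2^{i+1}R$ into $R$ \emph{chunks} of length $2^i$, omitting steps beyond $T-1$.

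Consider a chunk of length $s=2^i$ that starts with step $t$. Then $s$ divides $t$, and $s\le t/R$. A class $c\geq1$ with $2^c\geq s$ can be inspected only in the first step of the chunk. As classes are inspected in decreasing order, these inspections come before everything else in the chunk. We call all other operations of the chunk \emph{inner} operations.

\begin{lemma}\label{lem:cone}
Let $I$ be a consecutive sequence of inner operations of a chunk that starts with step $t$. The product of the bounds \eqref{eq:fanin} over the operations in $I$ is at most $W=B^{\gamma t}$. In particular, $|\Gamma_I(e)|\le W$ for every edge $e$. Moreover, $W\le n^{\delta/2}$, and if the phase has not stalled before step $t$, then $W\cdot|A_t|\le m$.
\end{lemma}

\begin{proof}
Let $s$ be the length of the chunk. There are at most $sL$ operations of class $0$, and together they contribute a factor of at most $B^{6sL}$. A class $c\geq1$ with $2^c<s$ is inspected at most $s/2^c$ times, so it contributes a factor of at most $d_c^{6s/2^c}=B^{6s}$. The product is thus at most $B^{6s(L+C)}\le B^{\gamma sR}\le B^{\gamma t}$, and it bounds $|\Gamma_I(e)|$ by \eqref{eq:compose}. Since $t\le T-1$, we have $W\le m^\gamma\le n^{\delta/2}$. Finally, without an earlier stall, $|A_t|\le m/B^t\le m/W$.
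\end{proof}

\subsection{Simulation of the Chunks}\label{sec:simulation}

\paragraph{Algorithm Details}
A single operation can be executed directly in $O(1)$ rounds. For an inspection, we sort the remaining incidences by bucket and count them. For a balancing iteration, we gather each class-$0$ bucket, which has $\poly(\log n)$ edges, on one machine. We execute the steps $t<R$ in this way, and test for stalling after each of them.

We then process the chunks in order. For a chunk that starts with step $t$, we do the following.
\begin{enumerate}
\item Execute directly the at most $C$ inspections that precede the inner operations.
\item Let $I$ be the sequence of inner operations. Pad it with idle operations, for which $\Gamma_o(e)=\{e\}$, until its length $M$ is a power of two. For all $e\in A_t$ and all dyadic subintervals $J$ of $I$, compute $\Gamma_J(e)$. Start with the intervals of length one, and double the length by means of \eqref{eq:compose}, treating all intervals of equal length in parallel.
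\item For each $e\in A_t$, bring the states of all edges in $\Gamma_I(e)$ to one machine, which computes the state of $e$ at the end of the chunk.
\item From the removal times, compute $|A_{t'+1}|$ for all steps $t'$ of the chunk. If one of these steps stalls, take the first one and stop.
\end{enumerate}

\paragraph{Implementation in the \mpc Model}
The sets for single operations are obtained by sorting the incidences by bucket and copying each relevant bucket to its members. In a doubling step, every pair $(e,e')$ with $e'\in\Gamma_{J_2}(e)$ requests a copy of the list $\Gamma_{J_1}(e')$, where $J_1$ and $J_2$ are the two halves of $J$. Each request first looks up the length of its list. Prefix sums then reserve that many memory cells for it, and each cell looks up one entry. A batch of lookups takes $O(1)$ rounds, even if many of them have the same key: we sort the lookups together with the table and spread the answers by a segmented prefix computation. One more sort removes duplicates. The states in item~3 are fetched in the same manner.

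\paragraph{Runtime}
The steps $t<R$ take $O(R(L+C))=O(R^2)$ rounds. We have $M\le2T(L+C)=\poly(\log n)$, so a chunk takes $O(C+\log M)=O(\log\log n)$ rounds. There are at most $R(1+\log T)=O(R\log\log n)$ chunks. A phase therefore takes
\[
O\big(R^2+R\log^2\log n\big)=O\big(\eta^{-4}\log^4\log n\big)
\]
rounds.

\paragraph{Memory Footprint}
Direct operations use $\tO(m)$ words. Now fix a chunk, an edge $e\in A_t$, and a dyadic interval $J$. Even before duplicates are removed, the list that we form for $\Gamma_J(e)$ is no longer than the product of the bounds \eqref{eq:fanin} over $J$. By Lemma~\ref{lem:cone}, this is at most $W\le n^{\delta/2}$. The list and the states of its edges thus fit on one machine. There are fewer than $2M$ dyadic intervals, and we start a chunk only if the phase has not stalled. By Lemma~\ref{lem:cone} again, all lists and states together occupy $M\cdot W\cdot|A_t|\cdot\poly(\log n)=\tO(m)$ words. The lists are discarded when the chunk ends.

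\begin{proof}[Proof of Lemma~\ref{lem:phase}]
The simulation reproduces the centralized algorithm up to the step in which it stalls, or up to its end, within the claimed bounds on rounds and memory. If the phase stalls in step $t$, then the state of each edge tells whether the edge belongs to $A_t'$ and, if so, its layer in that step. In $O(1)$ more rounds, we compute $|F_0|,\dots,|F_b|$ and return the set $X$ of Lemma~\ref{lem:stall}. Otherwise, each edge computes its part of the assignment of Lemma~\ref{lem:blend} from its own state, and we return this assignment together with the marks.
\end{proof}

\end{document}
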